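\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\g{{\bf g}}
\def\m{{\bf m}}
\def\M{{\bf M}}
\def\D{{\bf D}}
\def\R{{\bf R}}
\def\T{{\bf T}}
\def\Ric{{\bf Ric}}
\def\RRR{{\mathbb R}}
\def\GG{{\mathcal G}}
\def\EE{{\mathcal E}}
\def\NN{{\mathcal N}}
\def\OO{{\mathcal O}}
\def\PP{{\mathcal P}}
\def\VV{{\mathcal V}}
\def\BB{{\mathcal B}}
\def\Lie{{\mathcal L}}
\def\pr{\partial}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\eps{\epsilon}
\def\la{\lambda}
\def\ka{\kappa}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Killing vector-fields and timelike hypersurfaces]{On the failure of local extension of Killing vector-fields across timelike hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

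\begin{abstract}
Ionescu and Klainerman proved that Killing vector-fields of a smooth Ricci flat metric extend across strongly pseudo-convex hypersurfaces, and that they may fail to extend across null ones. We show that extension can also fail across a non-characteristic hypersurface. We construct a $C^\infty$ vacuum metric, in $3+1$ dimensions, which is exactly the Minkowski metric on one side of a timelike hyperplane and has no nontrivial Killing vector-field near any point of the hyperplane. In particular, Holmgren's uniqueness theorem is false for the Einstein vacuum equations. We also settle the cases left open by their stationary counterexample on the Kerr horizon: there is no such example for Schwarzschild, nor at the poles of a sub-extremal Kerr horizon.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper is concerned with the propagation of symmetries in smooth vacuum space-times. We study the following local question:

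\textit{Let $(\M,\g)$ be a smooth Lorentz manifold with $\Ric(\g)=0$, and let $Z$ be a Killing vector-field in a domain $O\subset\M$ whose boundary is smooth and not null at a point $p$. Must $Z$ extend as a Killing vector-field to a neighborhood of $p$?}

For real analytic metrics the answer is yes, by a theorem of Nomizu \cite{No}. For smooth metrics the known answer involves a convexity condition.

\begin{definition}\label{pc}
Let $O=\{f<0\}$ near $p$, where $f(p)=0$ and $df(p)\neq0$. The domain $O$ is called strongly pseudo-convex at $p$ if
\begin{equation}\label{pc1}
\D^2f(X,X)<0
\end{equation}
for every null vector $X\neq 0$ tangent to $\pr O$ at $p$.
\end{definition}

\begin{theorem}[Ionescu--Klainerman \cite{IK}]\label{IKthm}
Let $(\M,\g)$ be a smooth Ricci flat pseudo-riemannian manifold. If $O$ is strongly pseudo-convex at $p$, then every Killing vector-field in $O$ has a Killing extension to a neighborhood of $p$.
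\end{theorem}

This improved a result of \cite{AIK}. There is a parallel uniqueness theorem for vacuum metrics \cite{Al}, and there are later versions for the Einstein--Maxwell equations \cite{Gi} and for compact non-degenerate horizons \cite{Pe}. Ionescu and Klainerman ask whether \eqref{pc1} is necessary, and they answer in part by constructing counterexamples across \emph{null} hypersurfaces. These come from the characteristic initial value problem, and reflect a lack of uniqueness which is already present for the flat wave equation. Since \eqref{pc1} is automatic for spacelike boundaries, what remains is the timelike case.

This case is of a different nature. The flat wave equation and the linearized vacuum equations on Minkowski space do have the unique continuation property across timelike hypersurfaces, by Holmgren's theorem. Alinhac \cite{Ali} and Alinhac--Baouendi \cite{AB} showed that, without pseudo-convexity, this property can be destroyed by adding a smooth complex potential to the wave operator. The potential is an output of their construction, and the vacuum equations have no such free coefficient. M\'etivier \cite{Me} found analytic nonlinear systems which violate Holmgren's theorem, but they are not wave equations. For a fixed nonlinear wave equation the problem is described as open by Guisset and Shao \cite{GS}, who also raise it for the Einstein equations at an anti-de Sitter boundary; see also the recent discussion in \cite{LL}.

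Our main result answers the question above in the negative. We write points of $\RRR^4$ as $(x,y)$, with $y=(y^0,y^1,y^2)$ and $t=y^0$, and we let
\[
\m=dx^2-dt^2+(dy^1)^2+(dy^2)^2 .
\]

\begin{theorem}\label{main}
Let $\M=(-1,1)^4$ and $O=\M\cap\{x<0\}$. There is a $C^\infty$ Lorentz metric $\g$ in $\M$ with the following properties:

(i) $\Ric(\g)=0$ in $\M$, and $\g=\m$ in $O$;

(ii) if $V\subseteq\M$ is a connected open set which meets $\{x=0\}$, then every Killing vector-field of $\g$ in $V$ vanishes identically.

The metric $\g$ can be chosen arbitrarily close to $\m$ in any given $C^k$ norm.
\end{theorem}

Thus all ten symmetries of Minkowski space are lost at every point of a totally geodesic timelike hypersurface. To our knowledge this is the first counterexample to extension, or to unique continuation of vacuum metrics, across a non-characteristic hypersurface. We note three consequences.

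\begin{enumerate}
\item The strict inequality in Theorem \ref{IKthm} cannot be relaxed to $\D^2f(X,X)\le0$, even for timelike boundaries. For the Minkowski domains $\{x<bt^2\}$ the threshold is exact. If $b>0$, every Killing vector-field extends near the origin in every smooth vacuum extension of the metric. If $b\le0$, there is a vacuum extension in which no nonzero one does.
\item The metrics $\g$ and $\m$ agree to infinite order on $\{x=0\}$, but they are not isometric near any of its points. So Cauchy data on a timelike hypersurface, even real analytic data, do not determine a smooth vacuum metric up to isometry.
\item Products of $\g$ with Euclidean factors give examples in every dimension $\ge4$ in which $\pr_x$ does not extend. Indeed, the flow of an extension would carry curved points into the flat region.
\end{enumerate}

We do not claim that counterexamples exist for every background and every hypersurface violating \eqref{pc1}. Our proof uses the flatness of the metric in $O$.

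Our second result completes the counterexample of \cite{IK} on the Kerr horizon. Let $(\mathcal K(m,a),\g)$, $0\le a<m$, be the maximally extended Kerr space-time and $\T$ its stationary Killing vector-field. Let $\mathbf E$ be a domain of outer communications, and let $\mathcal H^-\subset\pr\mathbf E$ be its past horizon with the bifurcation sphere removed. It is proved in \cite{IK} that if $a>0$ and $p\in\mathcal H^-$ is not on the axis, then the metric can be changed inside $\mathbf E$, near $p$, so that it remains stationary and vacuum while the rotational Killing vector-field has no extension commuting with $\T$. The case $a=0$ is stated there as an open problem. The points not covered are exactly those at which $\T$ is null, and at these points the opposite conclusion holds.

\begin{theorem}\label{kerr}
Assume that $0\le a<m$, that $p\in\mathcal H^-$, and that either $a=0$ or $p$ lies on the axis. Let $\widetilde\g$ be a smooth Lorentz metric in a neighborhood $U$ of $p$ such that
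\[
\Ric(\widetilde\g)=0\ \text{ in }U,\qquad \Lie_\T\widetilde\g=0\ \text{ in }U,\qquad \widetilde\g=\g\ \text{ in }U\setminus\mathbf E .
\]
Then every Killing vector-field of $\mathcal K(m,a)$ extends from $U\setminus\overline{\mathbf E}$ to a neighborhood of $p$, as a Killing vector-field of $\widetilde\g$ commuting with $\T$.
\end{theorem}

The hypotheses concern a neighborhood of a single point. In contrast with \cite{AIK}, \cite{Pe}, and the recent global uniqueness theorem \cite{HLLZ}, the metric $\widetilde\g$ is not assumed to have a bifurcation surface or a compact horizon section. The proof is short: it combines Theorem \ref{IKthm} with the idea of R\'acz and Wald \cite{RW} of using a Killing flow to attach a bifurcation surface.

Theorem \ref{main} is proved in section \ref{sec2} and Theorem \ref{kerr} in section \ref{sec3}.

\section{Proof of Theorem \ref{main}}\label{sec2}

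We obtain $\g$ as a limit of approximate solutions which are flat in a decreasing sequence of half-spaces. Suppose that the current error has size $\eps$. By Holmgren's theorem we cannot expect to remove it with a solution of the linearized equations supported in a half-space. We show, however, that it can be removed up to a source which lives in a thin slab of the flat region and contains only finitely many tangential frequencies, all of them \emph{spacelike}. A spacelike covector in $\RRR^{1,2}$ is orthogonal to two null directions. We send pairs of high-frequency gravitational waves of amplitude about $\eps^{1/2}$ along these directions, parallel to the boundary, and tune their beats so that they cancel the source. The new error has size about $\eps^{3/2}$, and the flat region has lost one thin slab.

Several ingredients come from earlier work. Beams in slabs accumulating at the boundary appear in \cite{AB}. That high-frequency vacuum waves act as null dust goes back to \cite{Is,CB,Bu}; see \cite{HL,To} for rigorous results. Cancelling an error by the quadratic interaction of oscillations, and smoothing at each step of a Newton scheme, are ideas of Nash \cite{Na1,Na2}. In the linear step we use a wave--transport system of the kind used in \cite{AIK,Al,IK} to prove uniqueness, and we transpose it in the manner of Wald \cite{Wa}.

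\subsection{Notation}

Greek indices refer to all four coordinates, and the indices $a,b$ to $y$. Norms of tensors are norms of their components, and $Q_r=[-r,r]^3$. For $\xi\in\RRR^3$ we set $\langle\xi,\xi\rangle=-\xi_0^2+\xi_1^2+\xi_2^2$, and $\ka=\ka(\xi)=\langle\xi,\xi\rangle^{1/2}$ if $\xi$ is spacelike. Let
\[
\Lambda=\{\xi\in\mathbb Z^3:\langle\xi,\xi\rangle\ge1\}.
\]
We work with the density $\GG(\g)^{\al\be}=|\det\g|^{1/2}\big(\Ric^{\al\be}-\frac12(\mathrm{tr}\,\Ric)\g^{\al\be}\big)$. It satisfies the Bianchi identity
\begin{equation}\label{bianchi}
\pr_\al\GG^{\al\be}+\Gamma^\be_{\al\ga}\GG^{\al\ga}=0.
\end{equation}
Its linearization $\EE_\g$ is, up to sign, the Hessian of the Hilbert action. Hence $\EE_\g$ is formally symmetric with respect to Lebesgue measure, for every $\g$.

At the Minkowski metric we write $\GG(\m+h)=\EE h+\NN(h,h)+\ldots$, with $\NN$ symmetric and complex bilinear, and we move indices with $\m$. A symmetric tensor $S$ is \emph{conserved} if $\pr_\al S^{\al\be}=0$. Let $\check h=h-\frac12(\mathrm{tr}_\m h)\m$; this operation is an involution. We use the following standard facts, the last of which follows from \eqref{bianchi}:
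\begin{equation}\label{facts}
\begin{split}
&\EE(\Lie_Y\m)=0\ \text{ for every vector-field }Y,\\
&\EE h=-\tfrac12\square\check h\ \text{ if }\check h\text{ is conserved},\\
&\NN(h,h')\text{ is conserved if }\EE h=\EE h'=0.
\end{split}
\end{equation}

Given a null covector $\ell\in\RRR^3$ with $\ell_0=1$, rotate $(y^1,y^2)$ into coordinates $(z,z')$ such that $\ell\cdot y=t+z$, and let $e_\ell=dx\otimes dz'+dz'\otimes dx$. The plane wave $\m+f(\ell\cdot y)e_\ell$ has Ricci tensor $\big(-\frac12\mathrm{tr}(\ga^{-1}\ga'')+\frac14\mathrm{tr}((\ga^{-1}\ga')^2)\big)\ell\otimes\ell$, where $\ga$ is its $(x,z')$ block. The linear part vanishes and the quadratic part is $(ff''+\frac12f'^2)\ell\otimes\ell$. By polarization,
\begin{equation}\label{dust}
2\NN(e^{i\la\ell\cdot y}e_\ell,e^{-i\la\ell\cdot y}e_\ell)=-\la^2\,\ell\otimes\ell .
\end{equation}
We fix three such covectors $\ell^{(1)},\ell^{(2)},\ell^{(3)}$ which span $\RRR^3$.

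\subsection{Gravitational beams in Minkowski space}

In this subsection we cancel a source with spacelike frequencies, to second order, without leaving a thin slab.

\begin{proposition}\label{beams}
There is an absolute constant $C_0\ge1$ such that the following holds for every integer $N\ge1$ and every $\mu\ge\mu_0(N)$. Let
\begin{equation}\label{source}
S=\sum_{\xi\in\Lambda,\,|\xi|\le3\mu}S_\xi(x)e^{i\xi\cdot y},\qquad \mathrm{supp}\,S_\xi\subseteq[-1/\mu,1/\mu],
\end{equation}
be smooth, real and conserved, with $\|S_\xi\|_{C^j}\le\mu^j$ for $j\le N$. Then there are smooth real symmetric tensors $h_1,h_2$ in $\RRR\times Q_3$, supported in $|x|\le2/\mu$, such that
\begin{equation}\label{beams1}
\begin{split}
&\|\EE h_1\|_{C^0}+\|\EE h_2+\NN(h_1,h_1)+S\|_{C^0}\le\mu^{-N},\\
&\|h_1\|_{C^j}+\|h_2\|_{C^j}\le\mu^{C_0(j+1)},\qquad j\le N.
\end{split}
\end{equation}
Moreover, there are $\la\ge\mu$ and $x_1,x_2,x_3\in[-1/\mu,1/\mu]$ such that
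\begin{equation}\label{probe0}
h_1=2\la^{-1}\cos(\la\ell^{(i)}\cdot y)\,e_{\ell^{(i)}}\quad\text{ near }\{x=x_i\},\qquad i=1,2,3.
\end{equation}
\end{proposition}

It is essential that $C_0$ does not depend on $N$. In this subsection implicit constants may depend on $N$, while the exponents $C,C',C_1$ are absolute. A tensor is \emph{negligible} if it is $O(\mu^{-N-4})$ in $C^0(\RRR\times Q_3)$. It is \emph{removable} if, up to a negligible error, it equals $\EE h$ for some $h$ supported in $|x|\le2/\mu$ with $\|h\|_{C^j}\lesssim\mu^{C(j+1)}$, $j\le N$.

In this definition it is enough to have $h=0$ for $x\le-1/\mu$ and $h=\Lie_Y\m$ for $x\ge1/\mu$, where $h$ and $Y$ satisfy the stated bounds in $|x|\le 2/\mu$. Indeed, we can then subtract $\Lie_{\chi Y}\m$, where $\chi(x)$ increases from $0$ to $1$ in $[1/\mu,2/\mu]$.

Let $\xi=(\xi_0,\eta)\in\RRR^3$ satisfy $\ka\ge1/2$ and $|\xi|\le4\mu$. The null covectors orthogonal to $\xi$ are
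\[
\ell_\pm=\big(1,|\eta|^{-2}(\xi_0\eta\pm\ka\eta^\perp)\big),\qquad\text{and}\qquad\langle\ell_+,\ell_-\rangle=-2\ka^2/|\eta|^2 .
\]
To a tensor $F(x)e^{i\xi\cdot y}$ we associate the four \emph{moments}
\begin{equation}\label{moments}
\int e^{\pm\ka x}F(\ell_+,\ell_+)\,dx,\qquad\int e^{\pm\ka x}F(\ell_-,\ell_-)\,dx .
\end{equation}

\begin{lemma}\label{mom}
(a) Let $F(x)e^{i\xi\cdot y}$ be conserved and supported in $|x|\le1/\mu$, with $\|F\|_{C^j}\lesssim\mu^{C(j+1)}$ for $j\le N$. If its moments vanish, then it is removable.

(b) Let $I\subset[-1/\mu,1/\mu]$ be an interval of length $\mu^{-5}$. For each of the four moments there are $\ell\in\{\ell_+,\ell_-\}$ and a real function $\rho$, supported in the middle third of $I$, with $\|\rho\|_{C^j}\lesssim_j\mu^{C(j+1)}$, such that this moment of $\rho(x)e^{i\xi\cdot y}\ell\otimes\ell$ equals $1$ and the other three vanish.
\end{lemma}

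\begin{proof}[Proof of Lemma \ref{mom}]
(a) Let $\check h=H(x)e^{i\xi\cdot y}$, where $H''-\ka^2H=-2F$ and $H=0$ for $x\le-1/\mu$. The divergence of $\check h$ solves the homogeneous equation, so it vanishes, and $\EE h=Fe^{i\xi\cdot y}$. For $x\ge1/\mu$,
\[
H=\sum_\pm H_\pm e^{\pm\ka x},\qquad H_\pm=\mp\ka^{-1}\int e^{\mp\ka x}F\,dx .
\]
Fix a sign and let $k=(\pm\ka,i\xi)$, which is a complex null covector. The tensor $H_\pm$ lies in the six-dimensional space of symmetric tensors annihilating $k$. On this space the evaluations at $(\ell_+,\ell_+)$ and $(\ell_-,\ell_-)$ are independent, as one sees by testing on $\ell_-\otimes\ell_-$ and $\ell_+\otimes\ell_+$. Their common kernel is therefore the four-dimensional space of trace reversals of the tensors $k\otimes Y_0+Y_0\otimes k$, and by assumption it contains $H_\pm$. Thus $h$ has the form $\Lie_Y\m$ for $x\ge1/\mu$. The bounds follow from $|k\otimes Y_0+Y_0\otimes k|\ge|k||Y_0|$ and from $\ka|x|\le8$ for $|x|\le2/\mu$.

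(b) Let $\chi$ increase from $0$ to $1$ in the middle third of $I$. The function $(\pr_x^2-\ka^2)(\chi e^{\mp\ka x})$ has integral $\mp2\ka$ against $e^{\pm\ka x}$, and integral $0$ against $e^{\mp\ka x}$. Since $|\langle\ell_+,\ell_-\rangle|\gtrsim\mu^{-2}$, a multiple of it has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{beams}]
We first record a way to produce conserved tensors. Consider symmetric tensors $H=e^{i\eta\cdot(y^1,y^2)}f(t,x)$, and rotated coordinates $(z,z')$ in which $\pr_z$ acts on $H$ as multiplication by a nonzero number. The equations $\pr_\al H^{\al\be}=0$, taken first for $\be\ne z$ and then for $\be=z$, determine the components with an index $z$ from the other six, which are \emph{free}. We call this operation \emph{completion} in the direction $z$. It is a differential operator of order at most two with constant coefficients.

\medskip
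\emph{Step 1: a single beam.} Fix $\xi,\ell,I,\rho$ as in Lemma \ref{mom}(b). Let $\chi_I\in C_c^\infty(I)$ be a real cutoff, rescaled from a fixed one, equal to $1$ on the middle third of $I$. We use amplitudes which are formal series $\sum_{j\ge0}\la^{-j}f_j(t,x)$, where each $f_j$ is a polynomial in $t$ with coefficients in $C_c^\infty(I)$. For $p\in\{1,2\}$ and $q\in\{0,1,2\}$,
\begin{equation}\label{parax}
\begin{split}
\square\big(e^{i(p\la\ell+q\xi)\cdot y}f\big)&=e^{i(p\la\ell+q\xi)\cdot y}(D_q-2ip\la\pr_t)f,\\
D_q&=\pr_x^2-\pr_t^2-2iq\xi_0\pr_t-q^2\ka^2 .
\end{split}
\end{equation}
For these phases we complete in the direction $z$ given by $\ell\cdot y=t+z$. Since $\pr_z=i(p\la+q\xi_z)$, completion preserves our class of series.

For $q\in\{0,1\}$ let $\Xi_q=\sum_{j\ge1}\la^{-j}\Xi_{q,j}$ be the formal solution of
\[
\Xi_q^2+2(\la+q\xi_0)\Xi_q+\pr_x^2-q^2\ka^2=0 .
\]
Each $\Xi_{q,j}$ is a \emph{real} polynomial in $\pr_x^2$. The amplitudes
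\[
U_0=\exp(it\Xi_0)\chi_I,\qquad U_1=\exp(it\Xi_1)\rho
\]
satisfy $(D_q-2i\la\pr_t)U_q=0$. Let $\check u_q$ be the completion of $U_qe^{i(\la\ell+q\xi)\cdot y}e_\ell$. Then $\EE u_q=0$. The leading amplitudes of $u_0$ and $u_1$ are $\chi_Ie_\ell$ and $\rho e_\ell$, and the coefficient of $\la^{-j}$ has degree at most $j$ in $t$. The \emph{beam} with parameter $\zeta\in\mathbb C$, $|\zeta|\lesssim1$, is
\[
h=\la^{-1}(u_0+\zeta u_1)+\mathrm{c.c.},
\]
where c.c. denotes the complex conjugate. We have
\begin{equation}\label{three}
\begin{split}
\NN(h,h)={}&\big[\la^{-2}\NN(u_0+\zeta u_1,u_0+\zeta u_1)+\mathrm{c.c.}\big]\\
&+2\la^{-2}\big[\NN(u_0,\overline{u_0})+|\zeta|^2\NN(u_1,\overline{u_1})\big]\\
&+\big[2\zeta\la^{-2}\NN(u_1,\overline{u_0})+\mathrm{c.c.}\big].
\end{split}
\end{equation}

In all the series in this proof, each further power of $\la^{-1}$ costs a bounded number of derivatives and of factors $O(\mu)$. Hence the coefficients satisfy
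\begin{equation}\label{coef}
\|f_j\|_{C^l(|t|\le3,\,|x|\le1)}\lesssim_{j,l}\mu^{C'(1+j+l)},
\end{equation}
with $C'$ absolute. We set $\la=\mu^{C_1}$, with $C_1=10(C'+1)$, and truncate all series at an order $L=L(N)$. If $L$ is large, each formal identity below becomes a true identity with a negligible error. In particular $\EE h$ is negligible, and $\|h\|_{C^j}\lesssim\mu^{C(j+1)}$ for $j\le N$.

\medskip
\emph{Step 2: the first line of \eqref{three} is removable.} It consists of conserved series with phases $2\la\ell+q\xi$, and their conjugates. Let $F=\sum\la^{-j}F_j$ be the amplitude of one of them. On the free components we solve $(D_q-4i\la\pr_t)f=-2F$ by the recursion
\[
f_0=0,\qquad f_{j+1}=\frac1{4i}\int_0^t(D_qf_j+2F_j)\,dt' .
\]
Let $\check k$ be the completion of $fe^{i(2\la\ell+q\xi)\cdot y}$. Then $\EE k-Fe^{i(2\la\ell+q\xi)\cdot y}$ is conserved and its free components vanish, so it is zero. The tensor $k$ is supported in $x\in I$.

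\medskip
\emph{Step 3: the second line is removable.} Let $T=\la^{-2}\NN(u_q,\overline{u_q})$. It is conserved and depends only on $(t,x)$. Since $\pr_tU_q=i\Xi_qU_q$, its components are formal linear combinations, with constant coefficients, of products $\pr_x^kU_q\,\pr_x^{k'}\overline{U_q}$. The $t$ derivative of such a product is
\[
i\big(\Xi_q\pr_x^kU_q\cdot\pr_x^{k'}\overline{U_q}-\pr_x^kU_q\cdot\Xi_q\pr_x^{k'}\overline{U_q}\big).
\]
As $\Xi_q$ is even in $\pr_x$, this is the $x$ derivative of a combination of the same type. So every coefficient $T_j$ of $T$ satisfies $\pr_t^lT_j=\pr_x^lT_j^{(l)}$ for all $l$, with $T_j^{(l)}$ supported in $x\in I$. With $\pr_x^{-1}=\int_{-\infty}^x$, define
\[
\check k_j=-2\sum_{l\ge0}\pr_x^{-2l-2}\pr_t^{2l}T_j .
\]
The sum is finite, $\check k_j$ is conserved, and $\square\check k_j=-2T_j$. Thus $\EE k_j=T_j$. All second derivatives of $k_j$ are supported in $x\in I$. Therefore $k_j$, which vanishes to the left of $I$, is affine to the right of $I$. An affine symmetric tensor equals $\Lie_Y\m$ for a quadratic polynomial $Y$ with comparable coefficients, and the claim follows.

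\medskip
\emph{Step 4: the third line.} By \eqref{dust},
\begin{equation}\label{beat}
-2\la^{-2}\NN(u_1,\overline{u_0})=e^{i\xi\cdot y}\Big(\rho\,\ell\otimes\ell+\sum_{j\ge1}\la^{-j}B_j(t,x)\Big).
\end{equation}
Each $e^{i\xi\cdot y}B_j$ is conserved, and $B_j$ has degree at most $j$ in $t$. We trade this dependence on $t$ for nearby frequencies.

Fix a frequency $\xi^*$ of the sum \eqref{source}. Let $\sigma=\mu^{-2}$ and
\[
G(\xi^*)=\{\xi^*+(l\sigma,0,0):l=0,\ldots,L\}.
\]
For large $\mu$ all points of this set satisfy $\ka\ge1/2$ and $|\xi|\le4\mu$. Suppose that $\xi=\xi^*+(l\sigma,0,0)$. By the invertibility of Vandermonde matrices, for $0\le k\le L$ there are numbers $c_{kl'}=O(1)$ such that
\[
(\sigma t)^k=\sum_{l'=0}^Lc_{kl'}e^{i(l'-l)\sigma t}+O(\sigma^{L+1})\qquad\text{in }C^2([-3,3]).
\]
We now complete in the direction of $\eta=(\xi_1^*,\xi_2^*)$, for which $|\eta|\ge1$. Substitute the last formula in the free components of $B_1,\ldots,B_L$, and complete each resulting mode. By \eqref{coef} and the choice of $\la$, the truncation of \eqref{beat} equals, up to a negligible error,
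\begin{equation}\label{beat2}
\rho e^{i\xi\cdot y}\ell\otimes\ell+\sum_{\xi'\in G(\xi^*)}F_{\xi'}(x)e^{i\xi'\cdot y}.
\end{equation}
Here each term is conserved and supported in $x\in I$, $\|F_{\xi'}\|_{C^j}\lesssim\mu^{C(j+1)}$, and
\[
\|F_{\xi'}\|_{C^0}\lesssim\sum_{j=1}^L\mu^{2+C'(3+j)}(\la\sigma)^{-j}\lesssim\mu^{-1}.
\]

\medskip
\emph{Step 5: choice of the parameters.} For each $\xi^*$ we take $4(L+1)$ beams, one for each $\xi\in G(\xi^*)$ and each of its four moments. The moments of the corresponding tensors \eqref{beat2}, at the frequencies of $G(\xi^*)$, form a square matrix $\mathrm{Id}+O(\mu^{-1})$. So we can choose parameters $|\zeta|\lesssim1$ such that the sum of these tensors, with weights $\zeta$, has the same moments as $\frac12S_{\xi^*}e^{i\xi^*\cdot y}$ at every frequency of $G(\xi^*)$. By Lemma \ref{mom}(a) the difference is removable.

We add three beams with $\zeta=0$ and $\ell=\ell^{(1)},\ell^{(2)},\ell^{(3)}$; these involve neither $\xi$ nor $\rho$. The polynomials $\Xi_{0,j}$ have no constant term, so $U_0=1$ on the middle third of $I$. This gives \eqref{probe0}.

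There are $O(\mu^3)$ beams in all. We may therefore choose their intervals to be disjoint, so that distinct beams do not interact. Let $h_1$ be their sum. Since $S=\frac12\sum S_{\xi^*}e^{i\xi^*\cdot y}+\mathrm{c.c.}$, the tensor $\NN(h_1,h_1)+S$ is a sum of $O(\mu^3)$ removable tensors. This defines $h_2$, which we replace by its real part. The bounds \eqref{beams1} follow for large $\mu$.
\end{proof}

\subsection{Approximate solutions}

Let $\Omega(c,r)=(-\infty,c+r]\times Q_r$.

\begin{definition}
Let $s\ge40$ be an integer, $\eps\in(0,1)$, $c\in\RRR$ and $r\in[1,3/2]$. We denote by $\mathcal C(s,\eps,c,r)$ the set of smooth Lorentz metrics in $\RRR^4$ of the Gaussian form $\g=dx^2+\ga_{ab}(x,y)dy^ady^b$, such that $\g-\m$ has compact support in $[c,\infty)\times Q_{3-r}$ and
\[
\|\g-\m\|_{C^s}\le\eps^{-1},\qquad\|\GG(\g)\|_{C^0(\Omega(c,r))}\le\eps .
\]
\end{definition}

The linearized Riemann tensor of the plane wave in \eqref{probe0} is $\la\cos(\la\ell^{(i)}\cdot y)\mathcal W_i$, where $\mathcal W_i$ is a fixed nonzero constant tensor. The inductive step is the following.

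\begin{proposition}\label{step}
There are absolute constants $\delta_0>0$ and $s_*\ge2000$, and numbers $\eps_*(s)>0$, with the following property. Assume that $s\ge s_*$, $\eps\le\eps_*(s)$, $r\in[5/4,3/2]$, $\g\in\mathcal C(s,\eps,c,r)$ and $\|\g-\m\|_{C^{20}}\le\delta_0$. Let $d=1/\log(1/\eps)$. Then there is $\g'\in\mathcal C(s+1,\eps^{5/4},c-3d,r-3d)$ such that
\begin{equation}\label{step1}
\|\g'-\g\|_{C^j}\le\eps^{9/20},\qquad j\le s/100 .
\end{equation}
Moreover, there are $\varpi\ge\eps^{1/2}$, $\la\ge1/d$ and $x_1,x_2,x_3\in(c-3d,c)$ such that the tensor
\begin{equation}\label{step2}
\R(\g')-\varpi\cos(\la\ell^{(i)}\cdot y)\mathcal W_i
\end{equation}
and all its first derivatives are bounded by $\eps^{3/4}$ on $\{x_i\}\times Q_1$.
\end{proposition}

Until this proposition is proved we fix such a metric $\g$, and we translate $x$ so that $c=d$. Thus $\g=\m$ for $x\le d$. From now on, implicit constants depend only on $s$, the letter $C$ denotes absolute constants, $s$ is large compared to these, and $\eps$ is small in terms of $s$. Let
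\[
\theta=\eps^{-2/s},\qquad\mu=\theta^{1/(2C_0)} .
\]
Any power of $1/d$ with exponent depending only on $s$ is smaller than $\mu$. By interpolation,
\begin{equation}\label{interp}
\|\g\|_{C^{20+j}}\lesssim\theta^j,\qquad\|\GG(\g)\|_{C^j(\Omega(d,r))}\lesssim\eps\theta^{j+2},\qquad0\le j\le s-20 .
\end{equation}
We call a function $A$ a \emph{coefficient} if $\|A\|_{C^{10+j}}\lesssim\theta^j$ for $0\le j\le s-20$. We write
\[
f=\OO(\eps^k)\quad\text{ if }\quad\|f\|_{C^j}\lesssim\eps^k\theta^{j+C}\ \text{ for }0\le j\le s-C .
\]
The classes $\OO(\eps^k)$ multiply in the obvious way. They are preserved by differentiation, and by solving linear ordinary differential equations in $x$, with zero data, whose matrices are coefficients. The number of such operations which we perform on these classes is independent of $s$. We use freely the standard tame estimates for products, compositions and ordinary differential equations (see \cite{Ha}): high norms of the result are bounded linearly by high norms of the data, provided that low norms are bounded.

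\subsection{Tensorial equations}

Let $\mathcal D=(-3,3)^4$. Let $\mathcal R\phi$ denote the linearization at $\m$ of the covariant Riemann tensor, in the direction $\phi$. A symmetric tensor $\phi$ is \emph{tangential} if $\phi_{x\al}=0$. By a \emph{Volterra operator} we mean an operator $f\mapsto\int_x^3K(x,x',y)f(x',y)\,dx'$ whose kernel is a coefficient.

\begin{lemma}\label{tensor}
To each tangential $\phi\in C_c^\infty(\mathcal D)$ one can associate a vector-valued function $W\in C_c^\infty(\mathcal D)$, equal to $\mathcal R\phi$ for $x\le d$, such that
\begin{equation}\label{system}
\phi=\VV W,\qquad\PP W=\mathcal S\big(\EE_\g\phi+\GG(\g)\ast\VV'(\phi,\pr_x\phi)\big).
\end{equation}
Here $\VV,\VV'$ are Volterra operators, $\mathcal S$ is a second order differential operator and $\ast$ is a pointwise bilinear map, both built from coefficients, and
\begin{equation}\label{P}
\PP W=\square_\g W+A^\al\pr_\al W+AW+\int_x^3\big(K^a\pr_aW+KW\big)(x')\,dx' .
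\end{equation}
The scalar wave operator $\square_\g$ acts on each component. The matrices $A^\al(x,y)$, $A(x,y)$, $K^a(x,x',y)$, $K(x,x',y)$ are coefficients, and they vanish if $x\le d$ or $y\notin Q_2$. None of these operators depends on $\phi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{tensor}]
The $x$ lines are geodesics of each metric $\g_\sigma=\g+\sigma\phi$. Let $e_0,e_1,e_2,e_3=\pr_x$ be the $\g$-orthonormal frame which is parallel along these lines and equals the coordinate frame for $x\le d$. For $\g_\sigma$ we use the parallel frame which agrees with this one for $x\ge3$. Let $\vartheta^I$ be the dual forms, ${\omega^I}_J$ the connection forms, and $\R_{IJKL}$ the frame components of the curvature. Since $\omega(\pr_x)=0$, the structure equations give
\begin{equation}\label{transport}
\pr_x\vartheta^I_\al={\omega^I}_{3\al},\qquad\pr_x{\omega^I}_{J\al}={\R^I}_{J3L}\vartheta^L_\al .
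\end{equation}
For any metric the Bianchi identities imply an equation of the form
\begin{equation}\label{wave}
\D^I\D_I\R=\mathrm{Lin}(\D^2\Ric)+\mathrm{Quad}(\R),
\end{equation}
where $\mathrm{Lin}$ and $\mathrm{Quad}$ are universal linear and quadratic expressions in the frame components.

Let a dot denote $d/d\sigma$ at $\sigma=0$, and set $W=(\dot\R_{IJKL})$ and $B=(\dot\vartheta,\dot\omega)$. These vanish for $x$ near $3$ and for $y$ near $\pr Q_3$. For $x\le d$ the background curvature is zero, so the variation of the frame does not contribute and $W=\mathcal R\phi$. In particular $W$ has compact support.

Differentiating \eqref{transport} expresses $\pr_xB$ as a linear combination of $B$ and $W$. Hence $B$, and with it $\phi$, is a Volterra operator applied to $W$. Differentiating \eqref{wave} expresses $\square_\g W$ as a second order operator applied to $(\dot\Ric_{IJ})$, plus a linear combination of $W,\pr W,B,\pr B$. Every term in this combination has as a factor $\omega$, $\pr\vartheta$, $\R$, or a derivative of these, so it vanishes if $x\le d$ or $y\notin Q_2$. Eliminating $B$ gives the operator \eqref{P}.

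The components $\Ric_{IJ}$ are obtained from $\GG$ by an invertible linear map depending on $\vartheta$. So $(\dot\Ric_{IJ})$ is the image under this map of $\EE_\g\phi+\GG(\g)\ast\dot\vartheta$. Linearizing the equation of parallel transport, $\pr_x\vartheta^I_a=\frac12\ga^{bc}\pr_x\ga_{ac}\vartheta^I_b$, gives $\dot\vartheta=\VV'(\phi,\pr_x\phi)$. This proves \eqref{system}. All the matrices and kernels satisfy tame estimates in terms of $\g$ with a loss of at most ten derivatives, so they are coefficients by \eqref{interp}.
\end{proof}

\subsection{A Carleman inequality with a boundary term}

In this subsection $\|\cdot\|$ is the $L^2$ norm over $0<x<3$. We regard functions supported in $y\in(-\pi,\pi)^3$ as $2\pi$-periodic in $y$, with Fourier coefficients $\widehat v(x,\xi)$. Let
\[
\psi=x+x^2(200+t^2),\qquad\square_\tau=e^{\tau\psi}\square_\g e^{-\tau\psi},
\]
\[
\|v\|_\tau=\|\pr_xv\|+\|x\pr_yv\|+\tau\|v\|,\qquad\BB(v)^2=\sum_{\xi\in\Lambda}\ka(\xi)^2|\widehat v(0,\xi)|^2 .
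\]
The point of the next lemma is that only spacelike frequencies enter the boundary term.

\begin{lemma}\label{carl}
If $\delta_0$ is small enough, $\tau\ge C$, and $v\in C_c^\infty([0,3)\times(-\pi,\pi)^3)$, then
\begin{equation}\label{carl1}
\|v\|_\tau\le C\tau^{-1/2}\|\square_\tau v\|+C\BB(v).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{carl}]
We may assume that $v$ is real. Let $X$ be the $\g$-gradient of $\psi$, let $b=\square_\g\psi+x^2$, and set
\[
P_1v=\square_\g v+\tau^2\g(X,X)v,\qquad P_2v=2Xv+bv .
\]
Then $\square_\tau v=P_1v-\tau P_2v+\tau x^2v$. We integrate by parts with respect to the volume form of $\g$. Since $\g=\m$ near $x=0$ and $X=\pr_x$ on $x=0$,
\begin{equation}\label{ibp}
\begin{split}
-\int P_1v\,P_2v={}&\int(2\D^2\psi+x^2\g)(\D v,\D v)\\
&+\int\big[\tau^2(2\D^2\psi-x^2\g)(X,X)-\tfrac12\square_\g b\big]v^2\\
&+\int_{x=0}\big[(\pr_xv)^2+bv\pr_xv+(\tau^2-\tfrac12\pr_xb)v^2-\m^{ab}\pr_av\pr_bv\big].
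\end{split}
\end{equation}
For $|t|\le4$ and any vector $V$,
\[
\begin{split}
2V^\al V^\be\pr_\al\pr_\be\psi&=4(200+t^2)(V^x)^2+16xtV^xV^0+4x^2(V^0)^2\\
&\ge288(V^x)^2+2x^2(V^0)^2 .
\end{split}
\]
Since $\g=\m$ for $x\le0$, we have $|\g-\m|+|\Gamma|\le C\delta_0x^2$. Also $X^x\ge1$ and $|X^1|+|X^2|\le C\delta_0|X^0|$. For small $\delta_0$ and $0\le x\le3$ it follows that
\[
(2\D^2\psi+x^2\g)(V,V)\ge(V^x)^2+\tfrac12x^2|V|^2,\qquad(2\D^2\psi-x^2\g)(X,X)\ge1 .
\]
For large $\tau$ the first two lines of \eqref{ibp} are therefore at least $C^{-1}\|v\|_\tau^2$. In the last line the first three terms have a nonnegative sum, and the fourth contributes at least $-C\BB(v)^2$, by Parseval's identity. Hence
\[
\|v\|_\tau^2+\tau\|P_2v\|^2\le C\big(\|\square_\tau v\|+\tau\|v\|\big)\|P_2v\|+C\BB(v)^2,
\]
and \eqref{carl1} follows from the Cauchy--Schwarz inequality.
\end{proof}

We need a version of this estimate for $\PP$, in a norm of negative order. Let $4\le n\le s-20$ be an integer, and write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Let $\chi\ne0$ be an even test function in the unit ball of $\RRR^3$ with $\widehat\chi\ge0$. Let $J$ be the Fourier multiplier in $y$ with symbol $\widehat J(\xi)=(\widehat\chi\ast\langle\cdot\rangle^{-n})(\xi/\theta)$. Its kernel is real, even and supported in $|y|\le1/\theta$, and
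\[
\widehat J(\xi)\approx\langle\xi/\theta\rangle^{-n},\qquad|\nabla\widehat J(\xi)|\lesssim\theta^{-1}\langle\xi/\theta\rangle^{-n-1}.
\]

\begin{lemma}\label{neg}
For every $W\in C_c^\infty(\mathcal D)$,
\begin{equation}\label{neg1}
\|JW\|\lesssim\|J\PP W\|+\BB(JW).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{neg}]
By the mean value theorem,
\[
(\theta+|\xi'|)\,|\widehat J(\xi)-\widehat J(\xi')|\lesssim|\xi-\xi'|\,\langle(\xi-\xi')/\theta\rangle^{n+1}\widehat J(\xi').
\]
Young's inequality for Fourier series then gives, for functions $A,f$ of $y$,
\begin{equation}\label{comm}
\|J(Af)\|_{L^2_y}+\theta\|[J,A]f\|_{L^2_y}+\|[J,A]\pr_yf\|_{L^2_y}\lesssim|A|_*\|Jf\|_{L^2_y},
\end{equation}
where $|A|_*=\|A\|_{C^3}+\theta^{-n-1}\|A\|_{C^{n+4}}$. A coefficient satisfies $|A(x,\cdot)|_*\lesssim1$. If it vanishes for $x\le0$, then $|A(x,\cdot)|_*\lesssim x$. Factors involving $\psi$ are made periodic by a cutoff equal to $1$ for $|t|\le3.1$, which affects none of the expressions below.

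Let $v=e^{\tau\psi}W$. We claim that
\begin{equation}\label{claim}
\|\square_\tau Jv-J(e^{\tau\psi}\PP W)\|\lesssim(1+\tau/\theta)\|Jv\|_\tau,
\end{equation}
uniformly in $\tau\ge1$. Indeed, $J$ commutes with $\pr_x^2$, and \eqref{comm} gives
\[
\begin{split}
&\|[J,\ga^{ab}-\m^{ab}]\pr_a\pr_bv\|\lesssim\|x\pr_yJv\|,\\
&\tau\|[J,X^\al]\pr_\al v\|\lesssim\tau\|Jv\|+\tau\theta^{-1}\|\pr_xJv\|,\\
&\|[J,\tau^2\g(X,X)-\tau\square_\g\psi]v\|\lesssim\tau^2\theta^{-1}\|Jv\| .
\end{split}
\]
The first order part of $\square_\g$ and the terms $A^\al\pr_\al+A$ have coefficients which vanish for $x\le0$. They contribute $\lesssim\|x\pr Jv\|+\tau\|Jv\|$.

In the integral term of \eqref{P}, conjugation replaces $\pr_a$ by $\pr_a-\tau\pr_a\psi$ and multiplies the kernels by
\[
\exp\big(-\tau(x'-x)-\tau(x'^2-x^2)(200+t^2)\big).
\]
All $t$ derivatives of this factor are bounded uniformly in $\tau$ and in $0\le x\le x'$. At a given $x$ this term therefore contributes at most a constant times
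\[
\int_x^3x\big(\|\pr_yJv(x')\|_{L^2_y}+\tau\|Jv(x')\|_{L^2_y}\big)dx'\lesssim\|Jv\|_\tau,
\]
since $x\le x'$. This proves \eqref{claim}.

Now apply \eqref{carl1} to $Jv$. We fix $\tau=\tau(s)$ so large that the error \eqref{claim} is absorbed whenever $\theta\ge\tau$. Finally, $v=W$ on $x=0$, and the factors $e^{\pm\tau\psi}$ are removed by \eqref{comm}.
\end{proof}

\subsection{The linearized equations}

\begin{proposition}\label{linear}
There is a real symmetric tensor $w=\OO(\eps)$ in $(-\infty,2]\times Q_2$, vanishing for $x\le-d$, and a smooth real conserved tensor $S$ of the form \eqref{source}, with $\|S_\xi\|_{C^j}\lesssim_j\eps\theta^C\mu^j$ for all $j$, such that
\begin{equation}\label{linear1}
\GG(\g)+\EE_\g w=S+\OO(\eps^2)\qquad\text{in }\Omega(d,r-d).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{linear}]
Pairings $(\cdot,\cdot)$ and transposes are taken with respect to Lebesgue measure in $\mathcal D$. The transpose of a Volterra operator integrates from the left, at fixed $y$. Let $\chi_0$ be a cutoff equal to $1$ in $\Omega(d,r-d)$ and supported in $\Omega(d,r)$, with $|\pr^j\chi_0|\lesssim_j d^{-j}$. Let
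\[
F=-\VV^*(\chi_0\GG(\g)^{ab}).
\]
Then $F=\OO(\eps)$, and $F$ is supported in $x\ge d$, $y\in Q_r$. We fix $n=s-C$ so that $\|J^{-1}F\|\lesssim\eps\theta^C$.

\medskip
\emph{Step 1: duality.} By Lemma \ref{neg},
\[
|(F,W)|\lesssim\eps\theta^C\big(\|J\PP W\|+\BB(JW)\big),\qquad W\in C_c^\infty(\mathcal D).
\]
The Hahn--Banach theorem provides a function $\Psi_0$, supported in $x\ge0$, and vectors $q_\xi$, such that in the sense of distributions in $\mathcal D$
\begin{equation}\label{dual}
\PP^*\Psi_0=F+\delta(x)\sum_{\xi\in\Lambda}q_\xi e^{i\xi\cdot y},
\end{equation}
with $\|J^{-1}\Psi_0\|\lesssim\eps\theta^C$ and $|q_\xi|\lesssim\eps\theta^C\ka\widehat J(\xi)$. In particular,
\begin{equation}\label{dual2}
\|\pr_y^j\Psi_0\|+\sum_{\xi\in\Lambda}|\xi|^j|q_\xi|\lesssim\eps\theta^{j+C},\qquad j\le n-5 .
\end{equation}

\medskip
\emph{Step 2: removal of the high frequencies.} On functions supported in $|x|<d$ we have $\PP^*=\square$, the flat wave operator. Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ on $[-1/2,1/2]$. Put $\chi_\xi(x)=\chi(\mu x)$ if $|\xi|\le3\mu$, and $\chi_\xi(x)=\chi(x/d)$ otherwise. Then
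\[
(\pr_x^2-\ka^2)\Big(\chi_\xi\frac{e^{-\ka|x|}}{2\ka}\Big)=-\delta+f_\xi,
\]
with $f_\xi$ smooth. If $|\xi|\le3\mu$, then $f_\xi$ is supported in $|x|\le1/\mu$ and $\|f_\xi\|_{C^j}\lesssim_j\mu^{j+2}$. If $|\xi|>3\mu$, then $f_\xi$ is supported in $d/2\le|x|<d$, so
\begin{equation}\label{fxi}
\ka^l\|f_\xi\|_{C^j}\lesssim_{j,l}d^{-j-l-2}\qquad\text{for all }j,l .
\end{equation}

For $|\xi|>3\mu$ we construct functions $u_\xi(t,x)$ and $r_\xi(t,x)$, supported in $|x|<d$, with
\[
\square(u_\xi e^{i\xi\cdot y})=(r_\xi-f_\xi)e^{i\xi\cdot y},\qquad\|u_\xi\|_{C^s}\lesssim1,\qquad\|r_\xi\|_{C^s}\lesssim\eps .
\]
If $|\xi_0|<\mu$, then $\ka\ge\mu$. In this case we take $u_\xi=0$ and $r_\xi=f_\xi$, and use \eqref{fxi} with $l=l(s)$ large. If $|\xi_0|\ge\mu$, let $D=\pr_x^2-\pr_t^2-\ka^2$ and $\mathcal I=(2i\xi_0)^{-1}\int_0^t$. Since $\square(ue^{i\xi\cdot y})=e^{i\xi\cdot y}(D-2i\xi_0\pr_t)u$, we can take
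\[
u_\xi=\sum_{k=0}^{l-1}\mathcal I(D\mathcal I)^kf_\xi,\qquad r_\xi=(D\mathcal I)^lf_\xi .
\]
By \eqref{fxi} each factor $D\mathcal I$ gains $\mu^{-1}d^{-2}$, so the bounds hold for $l=l(s)$ large. Let $u_\xi=0$ for $|\xi|\le3\mu$, and define
\[
\Psi=\Psi_0+\sum_{\xi\in\Lambda}q_\xi\Big(\chi_\xi\frac{e^{-\ka|x|}}{2\ka}+u_\xi\Big)e^{i\xi\cdot y}.
\]
Then $\Psi=0$ for $x\le-d$, and
\begin{equation}\label{Psi}
\PP^*\Psi=F+f+f',\qquad f=\sum_{\xi\in\Lambda,\,|\xi|\le3\mu}q_\xi f_\xi(x)e^{i\xi\cdot y},
\end{equation}
where $f'=\OO(\eps^2)$ is supported in $|x|<d$. Taking real parts, we may assume that $\Psi,f,f'$ are real.

\medskip
\emph{Step 3: regularity.} We claim that
\[
\|\pr_x^k\pr_y^j\Psi\|_{L^2(\mathcal D)}\lesssim\eps\theta^{j+k+C},\qquad j+k\le s-C.
\]
For $k=0$ this follows from \eqref{dual2}. The right side of \eqref{Psi} is $\OO(\eps)$. The left side has the form $\pr_x^2\Psi+\pr_x(A'\Psi)$, with $A'$ a coefficient, plus terms with no $x$ derivative and at most two $y$ derivatives of $\Psi$, possibly under an integral in $x$. Integrating once from $x=-d$ gives the case $k=1$. Differentiating the equation gives the remaining cases by induction on $k$. The constant $C$ does not increase in this induction, because coefficients satisfy $\|A\|_{C^j}\lesssim\theta^j$ with no loss. By Sobolev embedding, $\Psi=\OO(\eps)$.

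\medskip
\emph{Step 4: the tangential equations.} Let $w=\mathcal S^*\Psi$ and $S=\mathcal R^*f$. The tensor $S$ is conserved, since $\mathcal R(\Lie_Y\m)=0$ for all $Y$. It has the form and the bounds stated in the proposition. Let $\phi\in C_c^\infty(\mathcal D)$ be tangential, and pair \eqref{Psi} with the function $W$ of Lemma \ref{tensor}. Since $W=\mathcal R\phi$ on the supports of $f$ and $f'$, we get
\[
\big(w,\EE_\g\phi+\GG(\g)\ast\VV'(\phi,\pr_x\phi)\big)=\big(-\chi_0\GG(\g)+S+\mathcal R^*f',\phi\big).
\]
The transpose of the term containing $\VV'$ integrates a product of $w$ and $\GG(\g)$ from the left, so it is $\OO(\eps^2)$ in $\Omega(d,r)$. Since $\EE_\g$ is symmetric, the tensor
\[
Y=\GG(\g)+\EE_\g w-S
\]
satisfies $Y^{ab}=\OO(\eps^2)$ in $\Omega(d,r-d)$.

\medskip
\emph{Step 5: the other equations.} We use \eqref{bianchi}, its linearization, and the fact that $\g=\m$ on the support of $S$. They give
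\[
\pr_\al Y^{\al\be}+\Gamma^\be_{\al\ga}Y^{\al\ga}=-\dot\Gamma^\be_{\al\ga}[w]\,\GG(\g)^{\al\ga}=\OO(\eps^2),
\]
where $\dot\Gamma[w]$ is the variation of the Christoffel symbols. For a Gaussian metric $\Gamma^\be_{xx}=\Gamma^x_{xa}=0$. So in $\Omega(d,r-d)$ this system is triangular:
\[
\pr_xY^{xa}+2\Gamma^a_{xb}Y^{xb}=\OO(\eps^2),\qquad\pr_xY^{xx}=-\pr_aY^{xa}+\OO(\eps^2).
\]
Since $Y=0$ for $x\le-d$, we obtain \eqref{linear1}.
\end{proof}

\subsection{The space-time metric}

\begin{proof}[Proof of Proposition \ref{step}]
Let $w,S$ be as in Proposition \ref{linear}. Fix $N=N(s)\ge s$ with $\mu^{-N}\le\eps$. For $\nu=\eps\theta^C$, with $C$ large enough, Proposition \ref{beams} applies to $S/\nu$ and provides $h_1,h_2$. In $(-\infty,2]\times Q_2$ let
\[
\widetilde\g=\g+w+\nu^{1/2}h_1+\nu h_2 .
\]
Since $\|h_i\|_{C^j}\le\theta^{(j+1)/2}$ and $\theta^s=\eps^{-2}$,
\begin{equation}\label{gt}
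\widetilde\g-\g=\OO(\eps^{1/2}),\qquad\|\widetilde\g\|_{C^{s-C}}\lesssim\eps^{-1}\theta^C,\qquad\widetilde\g=\m\ \text{ for }x\le-d .
\end{equation}
The tensors $h_1,h_2$ are supported where $\g=\m$. By Taylor's formula, in $C^0(\Omega(d,r-d))$,
\[
\GG(\widetilde\g)=\GG(\g)+\EE_\g w+\nu^{1/2}\EE h_1+\nu\big(\EE h_2+\NN(h_1,h_1)\big)+O(\eps^{3/2}\theta^C).
\]
By \eqref{linear1} and \eqref{beams1} the right side is $O(\eps^{3/2}\theta^C)$.

We now restore the Gaussian form. For $(x,y)\in\Omega(d,r)$, let $x\mapsto\Phi(x,y)$ be the $\widetilde\g$-geodesic which equals $(x,y)$ for $x\le-d$. By the Gauss lemma $\Phi^*\widetilde\g$ is Gaussian. The same construction for $\g$ gives the identity map. So \eqref{gt} and the geodesic equation imply
\[
\|\Phi-\mathrm{id}\|_{C^5}\lesssim\eps^{1/2}\theta^C,\qquad\|\Phi^*\widetilde\g\|_{C^{s-C}}\lesssim\eps^{-1}\theta^C .
\]
With $\chi_0$ as before, the metric $\widehat\g=\g+\chi_0(\Phi^*\widetilde\g-\g)$ is Gaussian, is defined in $\RRR^4$, and satisfies
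\[
\begin{split}
&\|\widehat\g-\g\|_{C^4}\lesssim\eps^{1/2}\theta^C,\qquad\|\widehat\g\|_{C^{s-C}}\lesssim\eps^{-1}\theta^C,\\
&\|\GG(\widehat\g)\|_{C^0(\Omega(d,r-2d))}\lesssim\eps^{3/2}\theta^C .
\end{split}
\]

Finally we smooth. Let $\varphi$ be a test function in the unit ball of $\RRR^4$, with integral $1$ and with vanishing moments of orders $1,\ldots,s$. Let $\Theta=\eps^{-3/s}$, and let $\g'$ be the convolution of $\widehat\g$ with $\Theta^4\varphi(\Theta\,\cdot)$. Then $\g'$ is smooth and Gaussian. Since $1/\Theta<d$, the tensor $\g'-\m$ has compact support in $[-2d,\infty)\times Q_{3-r+3d}$. Moreover,
\[
\begin{split}
&\|\g'-\widehat\g\|_{C^3}\lesssim\Theta^{C-s}\eps^{-1}\theta^C\le\eps^{2-C/s},\\
&\|\g'-\m\|_{C^{s+1}}\lesssim\Theta^C\eps^{-1}\theta^C\le\eps^{-1-C/s}.
\end{split}
\]
If $s_*$ is large and $\eps$ is small, it follows that $\g'\in\mathcal C(s+1,\eps^{5/4},-2d,r-3d)$. Interpolation between $\|\g'-\g\|_{C^0}\lesssim\eps^{1/2-C/s}$ and $\|\g'-\g\|_{C^s}\lesssim\eps^{-5/4}$ gives \eqref{step1}.

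For $x\le d$ we have $\R(\widetilde\g)=\nu^{1/2}\mathcal Rh_1+\OO(\eps)$, which is $\OO(\eps^{1/2})$. In $[-d/2,d/2]\times Q_1$, pulling back by $\Phi$ and smoothing change this tensor by $O(\eps\theta^C)$ in $C^1$. Hence \eqref{probe0} gives the assertion about \eqref{step2}, with $\varpi=\nu^{1/2}\la$.
\end{proof}

It remains to iterate, and to exclude Killing vector-fields in the limit.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $s_0\ge s_*$ and $\eps_0\le\eps_*(s_0)$, and define
\[
\eps_{k+1}=\eps_k^{5/4},\qquad d_k=\frac1{\log(1/\eps_k)},\qquad c_k=3\sum_{j\ge k}d_j,\qquad r_k=\frac54+c_k .
\]
The numbers $d_k$ decrease geometrically. We take $\eps_0$ so small that $c_0\le1/4$ and $\sum_k\eps_k^{9/20}\le\delta_0$. Let $s_{k+1}=s_k+1$ if $\eps_{k+1}\le\eps_*(s_k+1)$, and $s_{k+1}=s_k$ otherwise. Then $\eps_k\le\eps_*(s_k)$ for all $k$, and $s_k\to\infty$.

Starting from $\g_0=\m$, Proposition \ref{step} produces metrics $\g_k\in\mathcal C(s_k,\eps_k,c_k,r_k)$. The condition $\|\g_k-\m\|_{C^{20}}\le\delta_0$ is maintained by \eqref{step1}. Since $s_k\to\infty$, the same inequality shows that $\g_k$ converges in every $C^j$ norm to a smooth Lorentz metric $\g$. This metric equals $\m$ for $x\le0$, and $\GG(\g)=0$ in $\M$. This proves (i). Taking $s_0$ large and $\eps_0$ small makes $\g$ as close to $\m$ as we wish in any given $C^j$ norm.

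Let $\varpi_k,\la_k,x_{k,i}$ be the numbers obtained in passing from $\g_k$ to $\g_{k+1}$. Since $\|\g-\g_{k+1}\|_{C^3}=O(\eps_k^{9/16})$, the bound on \eqref{step2} gives
\begin{equation}\label{final}
\R(\g)=\varpi_k\cos(\la_k\ell^{(i)}\cdot y)\mathcal W_i+O(\eps_k^{9/16})\qquad\text{on }\{x_{k,i}\}\times Q_1,
\end{equation}
and this formula may be differentiated once in any direction. Here $\varpi_k\ge\eps_k^{1/2}$, $\la_k\to\infty$ and $x_{k,i}\to0$.

Let $Z$ be a Killing vector-field in $V$, and let $p\in V\cap\{x=0\}$. For each $i$, choose points $p_k\to p$ with $x(p_k)=x_{k,i}$ at which $\sin(\la_k\ell^{(i)}\cdot y)=1$. Evaluate the identity $\Lie_Z\R=0$ at $p_k$, divide by $\varpi_k\la_k$, and use \eqref{final}. In the limit we find $\ell^{(i)}_aZ^a(p)\mathcal W_i=0$. Since the covectors $\ell^{(i)}$ span $\RRR^3$, we have $Z^a(p)=0$.

If $Z^x(p)\ne0$, the flow of $Z$ or of $-Z$ maps a neighborhood of $p$ isometrically into $O$. Then $\g$ is flat near $p$, which contradicts \eqref{final}. So $Z$ vanishes on $V\cap\{x=0\}$. At $p$ the antisymmetric tensor $\D_\al Z_\be$ therefore annihilates a hyperplane, and so it is zero. A Killing vector-field in a connected set is determined by its $1$-jet at one point. Hence $Z\equiv0$ in $V$, which proves (ii).
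\end{proof}

\section{Proof of Theorem \ref{kerr}}\label{sec3}

We use the flow of $\T$ to extend $\widetilde\g$ up to the bifurcation sphere, and we apply Theorem \ref{IKthm} there. Near its bifurcate horizon the Kerr metric is smooth in Kruskal coordinates $(u,v,\vartheta)$, $\vartheta\in\mathbb S^2$; see \cite[Chapter 3]{ON}. In these coordinates $\mathbf E=\{u>0,v>0\}$, $\mathcal H^-=\{u>0,v=0\}$, the sphere $S_0=\{u=v=0\}$ is spacelike, and
\[
\T=\ka_+(v\pr_v-u\pr_u)-\Omega_+\pr_\phi .
\]
Here $\ka_+>0$ and $\Omega_+$ are constants, and $\Omega_+=0$ if $a=0$. Write $p=(u_0,0,\vartheta_0)$ and $p_0=(0,0,\vartheta_0)$. Our hypothesis says that $\Omega_+\pr_\phi$ vanishes at $\vartheta_0$. Its flow therefore preserves the small round discs $\Delta\subset\mathbb S^2$ centered at $\vartheta_0$.

For small $\Delta$ and $c>0$, the set $\mathcal U=\{u>0,\ |uv|<c,\ \vartheta\in\Delta\}$ is invariant under the flow of $\T$. Each orbit in $\mathcal U$ crosses the slice $\Sigma=\mathcal U\cap\{u=u_0\}$ exactly once, transversally, and $\Sigma$ has compact closure in $U$. So $h=\widetilde\g-\g$ extends from a neighborhood of $\Sigma$ to a $\T$-invariant tensor in $\mathcal U$. The metric $\g+h$ is Ricci flat in $\mathcal U$, and $h=0$ for $v\le0$.

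\begin{lemma}\label{smooth}
Extend $h$ by zero to $u\le0$. Then $\g+h$ is a smooth, Ricci flat, $\T$-invariant metric near $p_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{smooth}]
In $\mathcal U$ use the coordinates $(\log u,uv,\vartheta)$, with normal coordinates centered at $\vartheta_0$ in $\Delta$. The flow of $\T$ translates the first coordinate, fixes the second, and rotates $\vartheta$. So every derivative of the components of $h$ is bounded in $\mathcal U$. These components vanish for $uv\le0$, so each derivative is in fact $O(|uv|^N)$ for every $N$. For bounded $u$ and $v$, returning to the coordinates $(u,v,\vartheta)$ costs only finitely many powers of $1/u$ for each derivative. Thus all derivatives of $h$ tend to zero uniformly as $u\to0$, and the extension is smooth. The equations hold on $u=0$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kerr}]
As in \cite{IK0,AIK}, consider the function $f=uv+\delta(u+v)$, with $\delta>0$ small. Let $X\ne0$ be a null vector at $p_0$ with $X(f)=0$. Then $X(v)=-X(u)$. Since $S_0$ is spacelike, $X(u)\neq0$, and by compactness $|X(u)|\ge c'|X|$ with $c'>0$ independent of $\delta$. Therefore
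\[
\D^2f(X,X)=-2X(u)^2+O(\delta)|X|^2<0 .
\]
So the domain $\{f<0\}$ is strongly pseudo-convex at $p_0$, both for $\g$ and for $\g+h$. It is disjoint from the quadrant $\{u\ge0,v\ge0\}$, which contains the support of $h$.

Let $Z$ be a Killing vector-field of $\mathcal K(m,a)$; recall that $[\T,Z]=0$. By Theorem \ref{IKthm} there is a Killing vector-field $\widetilde Z$ of $\g+h$, in a coordinate ball $B$ centered at $p_0$, which equals $Z$ in $B\cap\{f<0\}$. The complement of the quadrant in $B$ is connected, so $\widetilde Z=Z$ on all of this complement. The Killing vector-field $[\T,\widetilde Z]$ vanishes on an open set, hence everywhere in $B$.

The flow of $\T$ carries $p$ along $\{v=0,\vartheta=\vartheta_0\}$ into $B$, and it preserves $\g+h$, $\mathbf E$ and $Z$. The pull-back of $\widetilde Z$ by this flow is the required extension near $p$.
\end{proof}

\end{document}
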